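\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\uu}{\mathbf{u}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Disjointness and Isomorphism of Stationary Gaussian Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\xi=\{\xi_n,n\in\Z\}$ and $\eta=\{\eta_n,n\in\Z\}$ be ergodic stationary
Gaussian processes with spectral measures $\sigma$ and $\tau$. They are called
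disjoint if they are independent in every stationary coupling. When all the
ergodic self-joinings of $\xi$ are Gaussian, Lema\'nczyk, Parreau and Thouvenot
proved that this happens if and only if $\sigma$ is singular to every translate
of $\tau$. We prove this criterion for arbitrary $\xi$ and $\eta$. Thus two
ergodic Gaussian systems are disjoint or have a common factor, and the class of
the spectral measure is an isomorphism invariant up to countably many
translations. The translations are needed even in zero entropy: we construct two
isomorphic Gaussian processes of entropy zero whose spectral measures are
mutually singular.
\end{abstract}

\section{Introduction}

Let $\xi=\{\xi_n,n\in\Z\}$ be a centered stationary Gaussian process with
spectral measure $\sigma$ on $\T=\R/\Z$, so that
\[
\E(\xi_0\xi_n)=\int_\T e^{2\pi in\theta}\sigma(d\theta),
\]
and let $T_\sigma$ be the shift on its path space. We assume that $\sigma$ has no
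atoms, which means that $T_\sigma$ is ergodic. Let $\eta$ be a second process of
this kind, with spectral measure $\tau$. Following Furstenberg \cite{Fu},
$T_\sigma$ and $T_\tau$ are \emph{disjoint} if the only stationary process with
marginals $\xi$ and $\eta$ is the independent one. Disjoint systems have no
nontrivial common factor. For general systems the converse is false \cite{Ru}.

If only jointly Gaussian couplings were allowed, the condition for disjointness
would be $\sigma\perp\tau$. However, the modulus of a complex Gaussian process is
not affected by a translation of its spectrum. This leads to the stronger
necessary condition
\begin{equation}
\sigma\perp\tau*\delta_\theta\qquad\text{for all }\theta\in\T. \label{cond}
\end{equation}
When $\sigma$ is absolutely continuous, (\ref{cond}) is also sufficient, because
a Bernoulli shift is disjoint from every system of entropy zero. Lema\'nczyk,
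Parreau and Thouvenot \cite{LPT}, continuing work on Kronecker spectra
\cite{FS}, \cite{Th}, proved that (\ref{cond}) is sufficient when all the ergodic
self-joinings of $T_\sigma$ are Gaussian. This includes the case where $T_\sigma$
has simple spectrum. To our knowledge theirs is the best result available, and
the problem for two arbitrary Gaussian systems has remained open. The obstacle is
that a coupling may correlate Wiener chaoses of any two orders, while
(\ref{cond}) says nothing about the convolution powers of $\sigma$ and $\tau$.

We prove that (\ref{cond}) is always sufficient (Theorem \ref{main}). It follows
that a stationary functional of $\xi$, however irregular, can be a Gaussian
process only if its spectral measure is absolutely continuous with respect to a
countable sum of translates of $\sigma$ (Proposition \ref{factor}).

A related question was studied by Hu and Nualart \cite{HN}, who showed that
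$\int_0^t\sign(B_s)dB_s$ is not a fractional Brownian motion when $B$ is a
fractional Brownian motion with $H\neq1/2$. They smooth the functional with the
heat kernel, obtain its chaos coefficients as derivatives, and then use a
martingale in a Brownian filtration to constrain the coefficient of order two
alone. A coefficient of order two also appears in our study of a coupling. After heat kernel smoothing, the
coefficient of order two of the logarithm of its density is a conditional
covariance operator. A martingale bounds this operator, condition (\ref{cond})
makes its mixed part negligible, and the mixed part controls the dependence of
all orders. The martingale bound comes from stochastic localization (see
\cite{El} and \cite{EM}). We also use Talagrand's transportation inequality
\cite{Ta} and a replacement argument of Lindeberg type.

Equivalent spectral measures give isomorphic systems. The converse fails in
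positive entropy, since all absolutely continuous measures give the same
Bernoulli shift. We show that it fails in zero entropy as well, and that the two
measures can even be mutually singular (Theorem \ref{example}). We know of no
earlier example. The isomorphism is built from stochastic integrals of the sign
of a Gaussian field. We do not obtain a complete classification up to
isomorphism.

Section 2 contains the notation and two lemmas on Gaussian noise. In Section 3 we
prove an estimate for couplings of Gaussian vectors that is uniform in the
dimension. Section 4 deduces the disjointness criterion, and Section 5 gives the
example.

\section{Preliminaries}

Let $V$ be an orthogonal operator on a real separable Hilbert space $H$, and let
$\{X(h),h\in H\}$ be an isonormal Gaussian process that generates the
$\sigma$-field. The \emph{Gaussian automorphism} $T_V$ is defined by
\[
X(h)\circ T_V=X(Vh).
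\]
We extend $X$ and $V$ linearly to the complexification $H^{\mathbb C}$. The
spectral measure of $v\in H^{\mathbb C}$ is given by $\langle V^kv,v\rangle=\int
e^{2\pi ik\theta}\sigma_v(d\theta)$. The \emph{spectral type} of $V$ is a finite
symmetric measure $\sigma$, unique up to equivalence, such that the measures
$\sigma_v$ are exactly the finite measures absolutely continuous with respect to
$\sigma$.

When $V$ has simple spectrum, $T_V$ is the shift $T_\sigma$ of the introduction,
but we allow any multiplicity. Direct sums of operators correspond to products of
automorphisms. The automorphism $T_V$ is ergodic if and only if $\sigma$ has no
atoms, and it has entropy zero if and only if $\sigma$ is singular. See
\cite{CFS} and \cite{dlR} for these facts.

A \emph{joining} of $T_V$ and $T_{V'}$ is a joint law for isonormal processes $X$
on $H$ and $Y$ on $H'$ which is unchanged when $(X,Y)$ is replaced by
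$(X(V\cdot),Y(V'\cdot))$. The automorphisms are disjoint if $X$ and $Y$ are
independent in every joining.

\begin{definition}
Let $H$ and $H'$ have finite dimension. A \emph{coupling} is a random vector
$Z=(X,Y)$ in $H\oplus H'$ such that each of $X$ and $Y$ is a standard Gaussian
vector. No assumption is made on their joint law.
\end{definition}

Talagrand's inequality \cite{Ta} states that
\[
W_2(\mu,\gamma)^2\leq2\,\mathrm{Ent}(\mu|\gamma)
\]
for every probability $\mu$ on $\R^d$. Here $\gamma$ is the standard Gaussian
law, $W_2$ is the quadratic Wasserstein distance and $\mathrm{Ent}$ is the
relative entropy. We use it in the following form.

\begin{lemma}
\label{decouple} Let $(X,Y)$ be a coupling and let $\Theta$ be a square
integrable random vector on the same probability space. Set $U=\Theta+\alpha G$,
where $\alpha>0$ and $G$ is a standard Gaussian vector independent of
$(X,Y,\Theta)$. On an extension of the space there is a vector
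$(\tilde X,\tilde Y)$ which is a coupling conditionally on $U$, and such that
\[
\E|X-\tilde X|^2\leq\alpha^{-2}\E|\Theta|^2,\qquad
\E|Y-\tilde Y|^2\leq\alpha^{-2}\E|\Theta|^2 .
\]
\end{lemma}

\begin{proof}
Let $\mu_U$ be the conditional law of $X$ given $U$, and denote mutual
information by $I$. By the data processing inequality,
\[
\E\,\mathrm{Ent}(\mu_U|\gamma)=I(X;U)\leq I(\Theta;U)
\leq\E\,\mathrm{Ent}\big(N(\Theta,\alpha^2)\,|\,N(0,\alpha^2)\big)
=\frac{\E|\Theta|^2}{2\alpha^2}.
\]
Given $U$ and $X$, draw $\tilde X$ from an optimal plan between $\mu_U$ and
$\gamma$. The plan can be chosen measurably in $U$ \cite[Corollary 5.22]{Vi}.
Talagrand's inequality gives the first bound, and $\tilde Y$ is constructed in
the same way.
\end{proof}

Now let $Z$ be a square integrable random vector in $\R^n$, let $B$ be an
independent Brownian motion in $\R^n$, and put
\begin{equation}
U_t=tZ+B_t,\qquad F_t(y)=\E\,e^{\langle y,Z\rangle-t|Z|^2/2}. \label{obs}
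\end{equation}
The function $F$ is smooth and positive on $(0,\infty)\times\R^n$, and $F_t$ is
the density of the law of $U_t$ with respect to that of $B_t$. By Bayes' formula,
the conditional law of $Z$ given $\{U_s,s\leq t\}$ depends only on $U_t$. Its
mean and covariance are
\begin{equation}
m_t=\nabla\log F_t(U_t),\qquad\Gamma_t=\nabla^2\log F_t(U_t). \label{hess}
\end{equation}
The next bound is standard in stochastic localization \cite{El}, \cite{EM}.

\begin{lemma}
\label{mart} We have $\int_0^\infty\E\|\Gamma_t\|_{HS}^2\,dt\leq\E|Z|^2$.
\end{lemma}

\begin{proof}
The process $\{m_t,t>0\}$ is a continuous martingale in the filtration of $U$,
and $\E|m_t|^2\leq\E|Z|^2$. By It\^o's formula and (\ref{hess}), the quadratic
variations of its coordinates on $[s,t]$ add up to
$\int_s^t\|\Gamma_r\|_{HS}^2dr$. Take expectations and let $s\to0$ and
$t\to\infty$.
\end{proof}

\section{Finite Dimension}

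In this section $H$ and $H'$ have finite dimension. A \emph{cycle} is a sequence
$\uu$ of the form
\[
u_k=(h_k,g_k)=(V^kh,V'^kg)\in H\oplus H',\qquad0\leq k<N,
\]
where $V$ and $V'$ are orthogonal operators whose $N$th powers are the identity.
We write $|\uu|$ for the common norm of the vectors $u_k$, and $\Av$ for the
average over $0\leq k<N$. Define
\begin{eqnarray*}
\beta(\uu)&=&\sup_A\,\Av|\langle Ah_k,g_k\rangle|,\\
\Delta(\uu)&=&\sup_Z\,\Av\big|\E e^{i\langle Z,u_k\rangle}-e^{-|\uu|^2/2}\big|,
\end{eqnarray*}
where $A$ runs over the linear contractions from $H$ to $H'$, and $Z$ over all
couplings. The first quantity measures correlations of order two, and the second
measures dependence of any kind. Our aim is to control $\Delta$ by $\beta$,
uniformly in $N$ and in the dimensions.

We shall use the nonnegative operator
\[
D=(\Av h_k\otimes h_k)\oplus(\Av g_k\otimes g_k).
\]
It commutes with $V\oplus V'$, and it satisfies
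\begin{equation}
\Tr D=|\uu|^2,\qquad\Av\langle z,u_k\rangle^2\leq2\langle Dz,z\rangle .
\label{frame}
\end{equation}
Cycles of small norm are handled by Taylor's formula.

\begin{lemma}
\label{small} For every cycle, $\Delta(\uu)\leq\min(|h|,|g|)$ and
$\Delta(\uu)\leq\beta(\uu)+|\uu|^3$.
\end{lemma}

\begin{proof}
Put $a=\langle X,h_k\rangle$ and $b=\langle Y,g_k\rangle$. The quantity to be
estimated is the bilinear covariance $\Cov(e^{ia},e^{ib})$. Its modulus is at
most $\|e^{ia}-1\|_2\leq|h|$, and likewise at most $|g|$.

Write $e^{ix}=1+ix+r(x)$, with $|r(x)|\leq x^2/2$. Then
\[
\Cov(e^{ia},e^{ib})=-\E(ab)+\Cov(ia,r(b))+\Cov(r(a),e^{ib}).
\]
The last two terms contribute at most $|h||g|^2+|h|^2|g|\leq|\uu|^3$. Finally
$\E(ab)=\langle Ah_k,g_k\rangle$, where the cross covariance $A$ of $X$ and $Y$
is a contraction.
\end{proof}

The next proposition covers the case where the eigenvalues of $D$ are comparable.

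\begin{proposition}
\label{flat} For all $R,\Lambda,\varepsilon>0$ there is $\beta_1>0$ such that
$\Delta(\uu)\leq\varepsilon$ for every cycle satisfying
\[
|\uu|\leq R,\qquad\|D\|\dim(H\oplus H')\leq\Lambda,\qquad\beta(\uu)\leq\beta_1 .
\]
\end{proposition}

\begin{proof}
It is enough to obtain the bound $6\varepsilon$. By Lemma \ref{small} we may
assume that $|h|,|g|>\varepsilon$. Set $n=\dim(H\oplus H')$ and
$t_0=\varepsilon^2/(2\Lambda)$. Fix a coupling $Z$ and define $U_t$ by
(\ref{obs}). Since $\E|Z|^2=n$, Lemma \ref{mart} provides $t\in[t_0,2t_0]$ with
$\E\|\Gamma_t\|_{HS}^2\leq n/t_0$.

\emph{Step 1: the coefficient of order two.} Let $C:H\to H'$ be the off-diagonal
block of $\Gamma_t$, and let $b>0$. In the singular value decomposition of $C$,
the terms with singular value at most $b$ form an operator of norm at most $b$.
The other singular values have sum at most $\|C\|_{HS}^2/b$. For unit vectors
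$e\in H$ and $e'\in H'$, the Cauchy--Schwarz inequality gives
$\Av|\langle e,h_k\rangle\langle e',g_k\rangle|\leq\|D\|$. Therefore
\[
\Av|\langle Ch_k,g_k\rangle|\leq b\,\beta(\uu)+\frac{\Lambda\|C\|_{HS}^2}{nb}.
\]
Taking expectations and then optimizing in $b$, we get
\begin{equation}
\Av\E|\langle Ch_k,g_k\rangle|\leq2\sqrt{\Lambda\beta(\uu)/t_0}. \label{second}
\end{equation}

\emph{Step 2: conditional independence.} Fix $k$. Let $\zeta\in\R^2$ be the pair
of coordinates of $Z$ along the orthonormal vectors $(h_k/|h|,0)$ and
$(0,g_k/|g|)$. Let $U^\perp$ be the component of $U_t$ orthogonal to these two
vectors, and let $\mu_k$ be the conditional law of $\zeta$ given $U^\perp$.

The other two coordinates of $U_t$ are $t\zeta$ plus a Gaussian noise independent
of $(\zeta,U^\perp)$. Hence, in the notation of Lemma \ref{plane} below,
\[
\E\Psi_t(\mu_k)=\E|\Cov(\zeta_1,\zeta_2\,|\,U_t)|
=\frac{\E|\langle Ch_k,g_k\rangle|}{|h||g|}.
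\]
Moreover $\E\int|z|^2\mu_k(dz)=2$. That lemma and (\ref{second}) yield
\begin{equation}
\Av\E\big|\hat\mu_k(|h|,|g|)-\hat\mu_k(|h|,0)\hat\mu_k(0,|g|)\big|
\leq3\varepsilon+\frac{2K}{\varepsilon^2}\sqrt{\Lambda\beta(\uu)/t_0},
\label{prod}
\end{equation}
where $K$ depends only on $R$, $t_0$ and $\varepsilon$.

\emph{Step 3: the conditional marginals.} Apply Lemma \ref{decouple} with
$\Theta=tZ$ and $\alpha=\sqrt t$. We obtain a standard Gaussian vector $\tilde X$
independent of $U_t$, with $\E|X-\tilde X|^2\leq tn$. Since
$\hat\mu_k(|h|,0)=\E(e^{i\langle X,h_k\rangle}|U^\perp)$ and $U^\perp$ is a
function of $U_t$,
\[
\Av\E\big|\hat\mu_k(|h|,0)-e^{-|h|^2/2}\big|
\leq\Av\E|\langle X-\tilde X,h_k\rangle|\leq\sqrt{\|D\|\,tn}\leq\varepsilon .
\]
The same bound holds for the second marginal. We have
$\E\hat\mu_k(|h|,|g|)=\E e^{i\langle Z,u_k\rangle}$, so (\ref{prod}) gives
\[
\Delta(\uu)\leq5\varepsilon+\frac{2K}{\varepsilon^2}\sqrt{\Lambda\beta(\uu)/t_0}.
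\]
This is at most $6\varepsilon$ if $\beta_1$ is small enough.
\end{proof}

\begin{lemma}
\label{plane} For a probability $\mu$ on $\R^2$ with characteristic function
$\hat\mu$, set
\begin{eqnarray*}
\chi(\mu)&=&\sup_{|a|,|b|\leq R}|\hat\mu(a,b)-\hat\mu(a,0)\hat\mu(0,b)|,\\
\Psi_t(\mu)&=&\E|\Cov(\zeta_1,\zeta_2\,|\,t\zeta+B_t)|,
\end{eqnarray*}
where $\zeta$ has law $\mu$ and $B$ is an independent planar Brownian motion. For
all $R,t_0,\varepsilon>0$ there is a constant $K$ such that, for all $\mu$ and
all $t\in[t_0,2t_0]$,
\[
\chi(\mu)\leq\varepsilon+\varepsilon\int|z|^2\mu(dz)+K\Psi_t(\mu).
\]
\end{lemma}

\begin{proof}
Let $F(y)=\int e^{\langle y,z\rangle-t|z|^2/2}\mu(dz)$. By (\ref{hess}),
\[
\Psi_t(\mu)=\int_{\R^2}|\partial_1\partial_2\log F(y)|\,F(y)\,
\frac{e^{-|y|^2/2t}}{2\pi t}\,dy.
\]
For fixed $y$, the function $F$ and its derivatives are integrals of bounded
continuous functions of $z$, which depend continuously on $t>0$ in the uniform
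norm. By Fatou's lemma, $\Psi_t(\mu)$ is lower semicontinuous in $(t,\mu)$ for
weak convergence.

If $\Psi_t(\mu)=0$, then $F(y_1,y_2)F(0,0)=F(y_1,0)F(0,y_2)$. By uniqueness of
Laplace transforms $e^{-t|z|^2/2}\mu(dz)$ is a product measure. So is $\mu$, and
hence $\chi(\mu)=0$.

The functional $\chi$ is weakly continuous. The set of pairs $(t,\mu)$ with
\[
t_0\leq t\leq2t_0,\qquad\int|z|^2\mu(dz)\leq2/\varepsilon,\qquad
\chi(\mu)\geq\varepsilon
\]
is therefore compact, and $\Psi\geq c$ on it for some $c>0$. Since $\chi\leq2$,
we can take $K=2/c$.
\end{proof}

We now remove the condition on $D$. The eigenvalues are divided into well
separated blocks, and each block turns out to be almost unaffected by
conditioning on the preceding ones.

\begin{proposition}
\label{key} For all $R,\varepsilon>0$ there is $\beta_0>0$ such that
$\Delta(\uu)\leq\varepsilon$ for every cycle with $|\uu|\leq R$ and
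$\beta(\uu)\leq\beta_0$.
\end{proposition}

\begin{proof}
Let $w,L>0$ and an integer $M\geq1$ be parameters to be fixed at the end, and put
$r=\lceil R^2/w\rceil$.

\emph{Step 1: the blocks.} Consider the measure
\[
\nu=\sum_pp\,\delta_{-\log p},
\]
where $p$ runs over the nonzero eigenvalues of $D$, counted with multiplicity.
Its mass is at most $R^2$. There is a nonempty set $Q$ of at most $r$ points such
that every component of $\R\setminus Q$ has mass at most $w$. Indeed, take the
points where the distribution function of $\nu$ first reaches $w,2w,\ldots$, or
any single point if there are none.

Let $\rho$ be the distance to $Q$. For some integer $0\leq s<M$, the set
$\{sL<\rho\leq(s+1)L\}$ has mass at most $R^2/M$. Its complement consists of two
kinds of intervals. The components of $\{\rho>(s+1)L\}$ will be called
\emph{light blocks}. There are at most $r+1$ of them, each has mass at most $w$,
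and each is at distance at least $L$ from all the other intervals. The components
of $\{\rho\leq sL\}$ are at most $r$ in number and have total length at most
$2rML$. Group together consecutive ones whose distance is less than $L$, and call
the resulting sets \emph{short blocks}. Their diameters are at most $3rML$.

List the blocks of positive mass from left to right as $J_1,\ldots,J_m$. Then
$m\leq2r+1$, and distinct blocks are at distance at least $L$. Let $P_j$ be the
spectral projection of $D$ associated with $J_j$. It preserves $H$ and $H'$ and
commutes with $V\oplus V'$. Hence $P_j\uu$ is a cycle in the range of $P_j$, its
associated operator is the restriction of $D$, and
\[
|P_j\uu|^2=w_j:=\nu(J_j),\qquad\beta(P_j\uu)\leq\beta(\uu).
\]
Put $\lambda_j=\|DP_j\|$ and $P_{<j}=P_1+\cdots+P_{j-1}$. The eigenvalues of $D$
on the range of $P_{<j}$ are at least $e^L\lambda_j$, and $\Tr D\leq R^2$. Thus
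\begin{equation}
\lambda_j\,\mathrm{rank}\,P_{<j}\leq R^2e^{-L}. \label{gap}
\end{equation}
In the same way, if $J_j$ is short,
\begin{equation}
\lambda_j\,\mathrm{rank}\,P_j\leq\Lambda:=R^2e^{3rML}. \label{short}
\end{equation}

\emph{Step 2: adding one block.} Fix a coupling $Z$. Define $\phi_0(k)=1$ and
\[
\phi_j(k)=\E\exp\big(i\langle P_{<j}Z+P_jZ,u_k\rangle\big).
\]
We claim that
\begin{equation}
\Av|\phi_j(k)-e^{-w_j/2}\phi_{j-1}(k)|\leq4Re^{-L/4}+\Delta(P_j\uu).
\label{step}
\end{equation}
Set $\alpha=e^{-L/4}$ and $U=P_{<j}Z+\alpha G$, where $G$ is an independent
standard Gaussian vector in the range of $P_{<j}$. Then
$\E|\langle U-P_{<j}Z,u_k\rangle|\leq\alpha R$.

Lemma \ref{decouple}, applied to the coupling $P_jZ$, gives a vector $\tilde Z$
in the range of $P_j$ which is a coupling conditionally on $U$, with
$\E|P_jZ-\tilde Z|^2\leq2\alpha^{-2}\,\mathrm{rank}\,P_{<j}$. By (\ref{frame})
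and (\ref{gap}),
\[
\Av\E|\langle P_jZ-\tilde Z,u_k\rangle|
\leq\big(4\alpha^{-2}\lambda_j\,\mathrm{rank}\,P_{<j}\big)^{1/2}\leq2\alpha R.
\]
Replace $P_{<j}Z$ by $U$ in both $\phi_j$ and $\phi_{j-1}$, and replace $P_jZ$ by
$\tilde Z$. The left side of (\ref{step}) changes by at most $4\alpha R$ and
becomes
\[
\Av\Big|\E\Big[e^{i\langle U,u_k\rangle}
\big(e^{i\langle\tilde Z,P_ju_k\rangle}-e^{-w_j/2}\big)\Big]\Big|
\leq\E\Av\Big|\E\big(e^{i\langle\tilde Z,P_ju_k\rangle}\,\big|\,U\big)
-e^{-w_j/2}\Big| .
\]
The last average is at most $\Delta(P_j\uu)$ almost surely. This proves
(\ref{step}).

\emph{Step 3: summation.} The component $v_k$ of $u_k$ orthogonal to all the
blocks satisfies $|v_k|^2\leq R^2/M$, and
$\E|\langle Z,v_k\rangle|\leq\sqrt2\,|v_k|$. Sum (\ref{step}) over $j$, and apply
Lemma \ref{small} to the light blocks, for which $\sum w_j^{3/2}\leq R^2\sqrt w$.
We obtain
\begin{eqnarray*}
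\Delta(\uu)&\leq&\Big(R\sqrt{\frac2M}+\frac{R^2}{2M}\Big)+R^2\sqrt w
+4(2r+1)Re^{-L/4}\\
&&+\,(r+1)\beta(\uu)+\sum_{J_j\text{ short}}\Delta(P_j\uu).
\end{eqnarray*}
Choose $M$ and $w$, and then $L$, so that each of the first three terms is at
most $\varepsilon/5$. Now $r$ and $\Lambda$ depend only on $R$ and $\varepsilon$.
There are at most $r$ short blocks, and by (\ref{short}) Proposition \ref{flat}
applies to each of them. So the last two terms are also at most $\varepsilon/5$
when $\beta_0$ is small enough.
\end{proof}

\section{Infinite Dimension}

Let $V$ and $V'$ be orthogonal operators on real separable Hilbert spaces $H$ and
$H'$, whose spectral types $\sigma$ and $\tau$ have no atoms. We approximate them
by periodic operators.

For $j\in\Z/N\Z$ let $I_j$ be the arc of length $1/N$ centered at $j/N$, and let
$\Pi_j$ be the corresponding spectral projection of $V$ in $H^{\mathbb C}$. Set
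\[
V_N=\sum_je^{2\pi ij/N}\Pi_j .
\]
Complex conjugation exchanges $\Pi_j$ and $\Pi_{-j}$, so $V_N$ is an orthogonal
operator on $H$. Its $N$th power is the identity, and
\begin{equation}
\|V^k-V_N^k\|\leq\pi k/N,\qquad k\geq0. \label{approx}
\end{equation}
Define $\Pi_j'$ and $V_N'$ in the same way. Given $h\in H$ and $g\in H'$, let
$\uu^N$ be the cycle $(V_N^kh,V_N'^kg)$, in the finite dimensional spaces spanned
by the vectors $V_N^kh$ and by the vectors $V_N'^kg$.

\begin{lemma}
\label{affinity} If (\ref{cond}) holds, then $\beta(\uu^N)\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $\sigma_h$ and $\tau_g$ be the spectral measures of $h$ and $g$. Put
$s_j=\sigma_h(I_j)$, $t_j=\tau_g(I_j)$ and
\[
\alpha_N=\max_l\sum_j\sqrt{s_jt_{j-l}}.
\]
For a contraction $A$, write
$\langle A\Pi_jh,\Pi'_{j'}g\rangle=a_{j,j'}\sqrt{s_jt_{j'}}$, with $a_{j,j'}=0$
if $s_jt_{j'}=0$. Every row and every column of the matrix $(a_{j,j'})$ has
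Euclidean norm at most one. Parseval's identity on $\Z/N\Z$ and two applications
of the Cauchy--Schwarz inequality give
\begin{eqnarray*}
\Av|\langle AV_N^kh,V_N'^kg\rangle|^2
&=&\sum_l\Big|\sum_ja_{j,j-l}\sqrt{s_jt_{j-l}}\Big|^2\\
&\leq&\alpha_N\sum_{j,j'}|a_{j,j'}|^2\sqrt{s_jt_{j'}}\ \leq\ \alpha_N|h||g|.
\end{eqnarray*}

It remains to show that $\alpha_N\to0$. Let $l_N$ attain the maximum. By
compactness it suffices to consider a subsequence along which $l_N/N$ converges
to some $\theta\in\T$. Let $\varepsilon>0$. Since
$\sigma_h\perp\tau_g*\delta_\theta$, there is a continuous $f:\T\to[0,1]$ with
\[
\int f\,d\sigma_h\leq\varepsilon,\qquad
\int(1-f)\,d(\tau_g*\delta_\theta)\leq\varepsilon .
\]
Splitting each term of $\alpha_N$ with the weights $f(j/N)$ and $1-f(j/N)$, we
find
\[
\alpha_N\leq|g|\Big(\sum_jf(j/N)s_j\Big)^{1/2}
+|h|\Big(\sum_j(1-f(j/N))t_{j-l_N}\Big)^{1/2}.
\]
The two sums converge to the two integrals above. Hence
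$\limsup\alpha_N\leq(|h|+|g|)\sqrt\varepsilon$ along the subsequence, and
$\varepsilon$ is arbitrary.
\end{proof}

We can now prove the main result. The implications from (a) to (b) and from (b)
to (c) are known (see \cite{Fu} and \cite{LPT}), and their proofs are included
for completeness.

\begin{theorem}
\label{main} Let $T_V$ and $T_{V'}$ be ergodic Gaussian automorphisms, and let
$\sigma$ and $\tau$ be the spectral types of $V$ and $V'$. The following are
equivalent.
\begin{itemize}
\item[(a)] $T_V$ and $T_{V'}$ are disjoint.
\item[(b)] $T_V$ and $T_{V'}$ have no nontrivial common factor.
\item[(c)] $\sigma\perp\tau*\delta_\theta$ for every $\theta\in\T$.
\end{itemize}
\end{theorem}

\begin{proof}
Assume (c), and consider a joining. Fix $h\in H$ and $g\in H'$. The number
\[
\phi=\E\exp\big(iX(V^kh)+iY(V'^kg)\big)
\]
does not depend on $k$. The restrictions of $X$ and $Y$ to the spaces of the
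cycle $\uu^N$ form a coupling $Z^N$. Let $0<\varepsilon<1$. By (\ref{approx}),
for $0\leq k\leq\varepsilon N$,
\[
\big|\phi-\E e^{i\langle Z^N,u^N_k\rangle}\big|\leq\pi\varepsilon(|h|+|g|).
\]
There are at least $\varepsilon N$ such integers $k$. Averaging over them gives
\[
\big|\phi-e^{-(|h|^2+|g|^2)/2}\big|
\leq\pi\varepsilon(|h|+|g|)+\varepsilon^{-1}\Delta(\uu^N).
\]
The norm $|\uu^N|$ does not depend on $N$, so $\Delta(\uu^N)\to0$ by Lemma
\ref{affinity} and Proposition \ref{key}. Letting $N\to\infty$ and then
$\varepsilon\to0$, we obtain
\[
\E e^{iX(h)+iY(g)}=\E e^{iX(h)}\,\E e^{iY(g)} .
\]
Since $h$ and $g$ are arbitrary, $X$ and $Y$ are independent. This proves (a).

The relatively independent joining over a nontrivial common factor is not the
product measure. Thus (a) implies (b).

Finally, suppose that (c) fails for some $\theta$. There is a finite measure
$\rho\neq0$ with $\rho\ll\tau$ and $\rho*\delta_\theta\ll\sigma$. As $\rho$ has no
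atoms, we may assume that it is carried by an arc $I$ such that each of $I$ and
$I+\theta$ is disjoint from its image under $x\mapsto-x$. Choose complex vectors
$v$ and $v'$ with spectral measures $\rho*\delta_\theta$ and $\rho$, and put
\[
\zeta_k=X(V^kv),\qquad\zeta_k'=Y(V'^kv').
\]
The choice of $I$ gives $\E(\zeta_k\zeta_l)=\E(\zeta_k'\zeta_l')=0$. Comparing
covariances, we see that $\{\zeta_k\}$ and $\{e^{2\pi ik\theta}\zeta_k'\}$ have
the same law. Therefore the nonconstant stationary processes $\{|\zeta_k|\}$ and
$\{|\zeta_k'|\}$ have the same law, and (b) fails.
\end{proof}

As an illustration, consider the Riesz products
\[
\sigma_c=\prod_{j\geq1}\Big(1+\frac c{\sqrt j}\cos(2\pi4^j\theta)\Big),
\qquad0<c\leq1.
\]
Two Riesz products on these frequencies are mutually singular when the difference
of their complex coefficients is not square summable \cite{Pe}. A translation
changes only the arguments of the coefficients. Hence the automorphisms
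$T_{\sigma_c}$ are pairwise disjoint. They all have entropy zero, and they all
have a Lebesgue component in their spectrum, because $\sigma_c*\sigma_c$ has a
square integrable density.

Theorem \ref{main} also restricts the Gaussian processes that can be obtained as
functionals of a given one.

\begin{proposition}
\label{factor} If $T_{V'}$ is a factor of $T_V$, there are
$\theta_1,\theta_2,\ldots\in\T$ such that
\[
\tau\ll\sum_{j\geq1}2^{-j}\sigma*\delta_{\theta_j}.
\]
If $T_V$ and $T_{V'}$ are isomorphic, such a relation holds in both directions.
\end{proposition}

\begin{proof}
For a countable symmetric set $S\subset\T$, let $\tau_S$ be the part of $\tau$
that is singular to $\sigma*\delta_\theta$ for all $\theta\in S$. It is
symmetric, and it decreases when $S$ increases. By taking a countable union we
find a set $S$ that minimizes its mass. Then $\tau_S$ is singular to every
translate of $\sigma$.

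The corresponding spectral subspace of $H'$ defines a Gaussian automorphism. It
is a factor of $T_V$, and it is disjoint from $T_V$ by Theorem \ref{main}. It
must therefore be trivial, so $\tau_S=0$.
\end{proof}

\section{The noise $\protect\int\sign(Z_x)\,W(dx)$}

We show here that the translations in Proposition \ref{factor} cannot be omitted,
even for isomorphisms in zero entropy.

Let $S$ be an invertible measure preserving transformation of a standard
$\sigma$-finite space $(E,m)$, and let $V\varphi=\varphi\circ S^{-1}$ on the real
space $L^2(m)$. Let $V_0$ be an orthogonal operator on a space $H_0$.

\begin{lemma}
\label{twist} Suppose that there is a measurable map $b$ from $E$ to the unit
sphere of $H_0$ with $b(Sx)=V_0b(x)$ almost everywhere. Then
$T_{V\oplus(-V_0)}$ and $T_{(-V)\oplus(-V_0)}$ are isomorphic.
\end{lemma}

\begin{proof}
Let $W$ and $Z$ be independent isonormal processes on $L^2(m)$ and $H_0$, and let
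$T=T_{V\oplus(-V_0)}$. Take a jointly measurable version of $Z_x=Z(b(x))$ and put
$s(x)=\sign(Z_x)$. Almost surely we have $s(x)=\pm1$ and $s(x)\circ T=-s(Sx)$ for
almost all $x$. Define
\[
W'(\varphi)=W(s\varphi)=\int_E\varphi(x)\sign(Z_x)\,W(dx),
\]
which is a Wiener integral conditionally on $Z$.

Multiplication by $s$ is an orthogonal involution. Hence $W'$ is an isonormal
process independent of $Z$, and $W(\varphi)=W'(s\varphi)$. In particular $(W',Z)$
generates the whole $\sigma$-field. Moreover
\[
W'(\varphi)\circ T=W\big(V(-(s\circ S)\varphi)\big)=-W(s\,V\varphi)=W'(-V\varphi).
\]
So $T$ acts on $(W',Z)$ as $T_{(-V)\oplus(-V_0)}$.
\end{proof}

We apply the lemma to a sequence of infinite invariant measures on an odometer.
Measures of this kind are classical; see \cite{HIK} and \cite{AN}. For
$j,\ell\geq1$ set
\[
p_j=2^{j^2+1}+1,\qquad q_j=p_1\cdots p_{j-1},\qquad
r_{\ell,j}=2^{j\min(\ell,j)}.
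\]
Then $q_j$ is odd, $2r_{\ell,j}<p_j$, and $r_{\ell,j}/r_{\ell+1,j}=2^{-j}$ for
$j>\ell$.

Consider the group of formal sums $x=\sum_{j\geq1}x_jq_j$, with digits
$0\leq x_j<p_j$ and addition with carry. Put
\[
E_{\ell,n}=\{x:x_j<r_{\ell,j}\text{ for }j\geq n\},\qquad
A_{\ell,n}=\{x\in E_{\ell,n}:x_j=0\text{ for }j<n\}.
\]
On $E_{\ell,n}$ take the product measure which gives mass $1/r_{\ell,j}$ to each
permitted value of $x_j$. These measures are consistent in $n$. They define a
nonatomic $\sigma$-finite measure $m_\ell$ on $E_\ell=\bigcup_nE_{\ell,n}$.

The set $E_{\ell,n}$ is the disjoint union of the \emph{levels} $k+A_{\ell,n}$,
$0\leq k<q_n$. The map $Sx=x+1$ carries each level except the last onto the next
one and preserves the measure there. Every nonzero point of $E_\ell$ lies in a
level other than the first and the last when $n$ is large. Thus $S$ is an
invertible measure preserving transformation of $(E_\ell,m_\ell)$. Let $V_\ell$
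be the associated operator on $L^2(m_\ell)$.

\begin{lemma}
\label{tower} The operators $V_\ell$ and $-V_\ell$, $\ell\geq1$, have simple
spectrum. Their spectral types are nonatomic, singular, and pairwise mutually
singular. For each $\ell$, the hypothesis of Lemma \ref{twist} holds with
$V=V_\ell$ and $V_0=V_{\ell+1}$.
\end{lemma}

\begin{proof}
Let $\mathcal L_n$ be the span of the indicators of the levels of $E_{\ell,n}$.
These spaces increase, their union is dense, and $\mathcal L_n$ lies in the
cyclic subspace generated by $\mathbf 1_{A_{\ell,n}}$. This implies that $V_\ell$
has simple spectrum, and so does $-V_\ell$.

Let $j\geq n$ and let $0\leq a\leq r_{\ell,j}$ be an integer. Adding $aq_j$ to a
point of $E_{\ell,n}$ changes only its $j$th digit. Consequently
\begin{equation}
\langle V_\ell^{aq_j}\varphi,\psi\rangle
=\Big(1-\frac a{r_{\ell,j}}\Big)\langle\varphi,\psi\rangle,
\qquad\varphi,\psi\in\mathcal L_n. \label{limits}
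\end{equation}
As $j\to\infty$ we therefore have the weak limits
\[
V_\ell^{q_j}\to I,\qquad(-V_\ell)^{q_j}\to-I,\qquad
V_\ell^{r_{\ell,j}q_j}\to0,\qquad
V_{\ell'}^{r_{\ell,j}q_j}\to I\quad(\ell'>\ell).
\]
The first limit excludes an absolutely continuous part, and the third excludes
eigenvalues. If the powers of two unitary operators along one sequence tend to
different scalars, every operator intertwining them is zero, so their spectral
types are mutually singular. This applies to any two of the operators
$\pm V_\ell$, since $r_{\ell,j}$ is even.

For the last assertion take the unit vector
$\varphi=\mathbf 1_{A_{\ell+1,1}}$ of $L^2(m_{\ell+1})$. If $x\in E_\ell$, then
(\ref{limits}) gives, for all large $j$,
\[
\|V_{\ell+1}^{x_jq_j}\varphi-\varphi\|^2=\frac{2x_j}{r_{\ell+1,j}}\leq2^{1-j}.
\]
Writing $x^{(n)}=\sum_{j<n}x_jq_j$, we conclude that
\[
b(x)=\lim_{n\to\infty}V_{\ell+1}^{x^{(n)}}\varphi
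\]
exists in norm and is a measurable function of $x$ with values in the unit
sphere. For large $n$ we have $(x+1)^{(n)}=x^{(n)}+1$. Hence
$b(x+1)=V_{\ell+1}b(x)$.
\end{proof}

\begin{theorem}
\label{example} There is an ergodic stationary Gaussian process $\{\xi_n\}$ of
entropy zero such that $\{\xi_n\}$ and $\{(-1)^n\xi_n\}$ have mutually singular
spectral measures and define isomorphic automorphisms.
\end{theorem}

\begin{proof}
Set
\[
U=V_1\oplus(-V_2)\oplus V_3\oplus(-V_4)\oplus\cdots .
\]
By Lemma \ref{tower}, $U$ has simple spectrum, and its spectral type $\sigma$ is
nonatomic, singular, and singular to the spectral type $\sigma*\delta_{1/2}$ of
$-U$. If $\xi$ has spectral measure $\sigma$, the two processes of the statement
define $T_U$ and $T_{-U}$.

Apply Lemma \ref{twist} to each of the pairs of indices $(1,2),(3,4),\ldots$, and
take the product of the resulting isomorphisms. This shows that $T_U$ is
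isomorphic to the Gaussian automorphism of
\[
(-V_1)\oplus(-V_2)\oplus(-V_3)\oplus(-V_4)\oplus\cdots .
\]
Now leave the first summand alone and apply the lemma to the pairs
$(2,3),(4,5),\ldots$. We arrive at the Gaussian automorphism of
\[
(-V_1)\oplus V_2\oplus(-V_3)\oplus V_4\oplus\cdots=-U.
\]
Hence $T_U$ and $T_{-U}$ are isomorphic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} J. Aaronson and M. Nadkarni, $L_\infty$ eigenvalues and $L_2$
spectra of non-singular transformations. \emph{Proc. London Math. Soc.}
\textbf{55} (1987), 538--570.

\bibitem{CFS} I. P. Cornfeld, S. V. Fomin and Ya. G. Sinai, \emph{Ergodic
Theory}. Springer, 1982.

\bibitem{EM} A. El Alaoui and A. Montanari, An information-theoretic view of
stochastic localization. \emph{IEEE Trans. Inform. Theory} \textbf{68} (2022),
7423--7426.

\bibitem{El} R. Eldan, Taming correlations through entropy-efficient measure
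decompositions with applications to mean-field approximation. \emph{Probab.
Theory Related Fields} \textbf{176} (2020), 737--755.

\bibitem{FS} C. Foia\c{s} and \c{S}. Str\u{a}til\u{a}, Ensembles de Kronecker
dans la th\'eorie ergodique. \emph{C. R. Acad. Sci. Paris} \textbf{267} (1968),
166--168.

\bibitem{Fu} H. Furstenberg, Disjointness in ergodic theory, minimal sets, and a
problem in Diophantine approximation. \emph{Math. Systems Theory} \textbf{1}
(1967), 1--49.

\bibitem{HIK} A. Hajian, Y. Ito and S. Kakutani, Invariant measures and orbits of
dissipative transformations. \emph{Adv. Math.} \textbf{9} (1972), 52--65.

\bibitem{HN} Y. Hu and D. Nualart, Some processes associated with fractional
Bessel processes. \emph{J. Theoret. Probab.} \textbf{18} (2005), 377--397.

\bibitem{LPT} M. Lema\'nczyk, F. Parreau and J.-P. Thouvenot, Gaussian
automorphisms whose ergodic self-joinings are Gaussian. \emph{Fund. Math.}
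\textbf{164} (2000), 253--293.

\bibitem{Pe} J. Peyri\`ere, \'Etude de quelques propri\'et\'es des produits de
Riesz. \emph{Ann. Inst. Fourier} \textbf{25} (1975), 127--169.

\bibitem{Ru} D. J. Rudolph, An example of a measure preserving map with minimal
self-joinings, and applications. \emph{J. Analyse Math.} \textbf{35} (1979),
97--122.

\bibitem{dlR} T. de la Rue, Entropie d'un syst\`eme dynamique gaussien: cas d'une
action de $\Z^d$. \emph{C. R. Acad. Sci. Paris} \textbf{317} (1993), 191--194.

\bibitem{Ta} M. Talagrand, Transportation cost for Gaussian and other product
measures. \emph{Geom. Funct. Anal.} \textbf{6} (1996), 587--600.

\bibitem{Th} J.-P. Thouvenot, Some properties and applications of joinings in
ergodic theory. In \emph{Ergodic Theory and its Connections with Harmonic
Analysis}, London Math. Soc. Lecture Note Ser. \textbf{205}, 1995, 207--235.

\bibitem{Vi} C. Villani, \emph{Optimal Transport: Old and New}. Springer, 2009.

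\end{thebibliography}

\end{document}
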